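\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assT}{Assumption T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Piic}{\mathbb P_{\mathsf{IIC}}}
\newcommand{\Eiic}{\mathbb E_{\mathsf{IIC}}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\C}{\mathcal C}
\newcommand{\Sa}{\mathcal S}
\newcommand{\M}{\mathsf M}
\newcommand{\K}{\mathsf K}
\newcommand{\tJ}{\mathsf J}
\newcommand{\nn}{\mathsf n}
\newcommand{\dd}{\mathsf d}
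\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\es}{\varnothing}

\begin{document}
\title{Backbone scaling limit of the IIC under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the triangle condition, without any smallness assumption, implies that the backbone of the incipient infinite cluster (IIC) converges to a Brownian or a stable motion. In particular, the scaling limit holds for spread-out models in every dimension above the upper critical one, as conjectured by Heydenreich, van der Hofstad, Hulshof and Miermont. We also show that the triangle condition determines the small-$k$ asymptotics of the critical two-point function. The proof uses a lace expansion that needs no small parameter.
\end{abstract}

\maketitle
\noindent{\small{\it MSC 2020.} 60K35, 60F17, 82B43.}

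\section{Introduction}
In high dimensions, critical percolation is expected to be \emph{universal}: on large scales, a long connection should look like a random walk, whatever the details of the model. Heydenreich, van der Hofstad, Hulshof and Miermont \cite{HHHM} made this precise for the backbone of the incipient infinite cluster. They obtained a Brownian or stable scaling limit for nearest-neighbor percolation in sufficiently high dimension, and for sufficiently spread-out models in more than \emph{twice} the upper critical dimension. They conjectured that the factor two can be removed.

We prove this conjecture, and we also remove the perturbative assumption. Apart from the requirement that the underlying random walk has a scaling limit, our only hypothesis is that the triangle diagram is finite.

\subsubsection*{The main innovations}
The classical lace expansion converges only when the triangle diagram is close to $1$. We expand only the interactions at distance greater than $R$, and treat the others exactly. This expansion converges for large $R$ because the \emph{tail} of a finite triangle is small. What remains is a finite linear system, and we show that it is non-degenerate by proving a Liouville theorem for a transfer operator. For tightness we use a chaining argument along random grids, which involves only increasing events and so costs no dimensions.

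\subsubsection*{Bond percolation on $\Z^d$}
Let $D$ be a probability distribution on $\Z^d\setminus\{0\}$. Under $\P_p$, the bonds $\{x,y\}$ are open independently with probability $pD(y-x)$, where $p\le1/\max D$. Let $p_c$ be the supremum of those $p$ for which all clusters are a.s.\ finite. We write $\P=\P_{p_c}$, $\tau(x)=\P(0\conn x)$ and $\hat f(k)=\sum_xf(x)\e^{ik\cdot x}$.

\begin{assA}[Step distribution]
$D$ is invariant under permutations and sign changes of the coordinates, its support generates $\Z^d$, and one of the following holds as $k\to0$, for some $v>0$:
\begin{itemize}
\item[(a)] $D$ has finite variance, so that $1-\hat D(k)\sim v|k|^2$. We then set $\alpha=2$.
\item[(b)] For some $\alpha\in(0,2]$ we have $D(x)\le C|x|^{-d-\alpha}$, and $1-\hat D(k)\sim v|k|^\alpha$ if $\alpha<2$, while $1-\hat D(k)\sim v|k|^2\log(1/|k|)$ if $\alpha=2$.
\end{itemize}
\end{assA}

\begin{assT}[Triangle condition]
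$(\tau*\tau*\tau)(0)<\infty$.
\end{assT}

Our $\alpha$ is the exponent called $2\wedge\alpha$ in \cite{HHHM}, and all models considered there satisfy Assumption~A. Assumption~T holds for the nearest-neighbor model when $d\ge11$ \cite{FH,HS}, and for the sufficiently spread-out models of \cite{HHHM} when $d>3\alpha$ \cite{HS,HHS}. It is also known for certain spread-out models of type (b) with $\alpha=2$ and $d=6$ \cite{CS19}, and for long-range models with $d\le3$ and $\alpha<d/3$ that are not spread out \cite{Hut24}.

\subsubsection*{The incipient infinite cluster}
Let $\chi(p)=\sum_x\P_p(0\conn x)$. Following \cite{HHH,HJ}, we define the IIC measure on cylinder events by
\begin{equation}\label{e:iic}
\Piic(E)=\lim_{p\nearrow p_c}\frac1{\chi(p)}\sum_x\P_p(E\cap\{0\conn x\}).
\end{equation}
The existence of this limit under Assumption~T is part of our result.

Let $\Piv(0,x)$ be the number of open pivotal bonds for $0\conn x$, with $\Piv(0,x)=\infty$ if there is no connection. Deleting these bonds splits the cluster of $0$ into \emph{beads}, which we number $0,1,\dots$ from $0$ towards $x$. Every open path from $0$ to $x$ enters bead $i$ at its \emph{entrance} $t_i$ and leaves at its \emph{exit} $u_i$. Here $t_0=0$, and the last exit is $x$. The \emph{sausage} $\Sa_i$ is the set of vertices on self-avoiding open paths from $t_i$ to $u_i$. Under $\Piic$ the same definitions apply to $0\conn\infty$, and the \emph{backbone} is the union of the sausages.

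\subsection{Main results}
Let $f_\alpha(n)=(vn)^{-1/\alpha}$, except in case (b) with $\alpha=2$, where $f_\alpha(n)=(\frac12vn\log n)^{-1/2}$. Then $n[1-\hat D(f_\alpha(n)k)]\to|k|^\alpha$. Let $B^{(\alpha)}$ be the L\'evy process with $\E\exp(ik\cdot B^{(\alpha)}_t)=\exp(-t|k|^\alpha)$.

Under $\Piic$, let $S_i=t_i$ and $X_n(t)=f_\alpha(n)S_{\lfloor nt\rfloor}$. Let $\P^*_n$ be the probability measure on pairs $(\omega,x)$ that is proportional to $\P(\mathrm d\omega)\1\{\Piv(0,x)=n-1\}$. Under $\P_n^*$, let $S'_i=t_i$ for $i<n$, let $S'_n=x$, and put $Y_n(t)=f_\alpha(n)S'_{\lfloor nt\rfloor}$.

\begin{theorem}[Backbone scaling limit]\label{t:main}
Under Assumptions A and T, the limit \eqref{e:iic} exists, and there is $K\in(0,\infty)$ such that
\[
X_n\Rightarrow K^{1/\alpha}B^{(\alpha)}\qquad\text{and}\qquad Y_n\Rightarrow K^{1/\alpha}B^{(\alpha)}
\]
in the Skorokhod $J_1$ topology on $\mathbb D([0,\infty),\R^d)$ and $\mathbb D([0,1],\R^d)$, respectively.
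\end{theorem}

The corresponding statement for the whole backbone is proved in \cite{HHHM} under an additional hypothesis (Hypothesis H there), which we do not need. We also identify the other natural time parameters. Write $d_{\rm chem}$ for the graph distance and $R_{\rm eff}$ for the effective resistance in the cluster.

\begin{theorem}[The backbone as a set, and its length]\label{t:set}
Under Assumptions A and T, the following hold under $\Piic$.
\begin{itemize}
\item[(i)] For every $T>0$, the set $f_\alpha(n)\bigcup_{i\le nT}\Sa_i$ converges in distribution, for the Hausdorff metric, to the closure of $\{K^{1/\alpha}B^{(\alpha)}_t:t\le T\}$.
\item[(ii)] $d_{\rm chem}(0,S_n)/n$ and $R_{\rm eff}(0,S_n)/n$ converge in probability to constants in $[1,\infty)$.
\end{itemize}
\end{theorem}

\subsection{Further results}
Let $T_z(x)=\E[z^{\Piv(0,x)}]$ for $|z|<1$, with $z^\infty=0$.

\begin{theorem}[The two-point function]\label{t:two}
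Under Assumptions A and T, the limit $A_0=\lim_n\sum_x\P(\Piv(0,x)=n)$ exists in $(0,\infty)$, and
\begin{equation}\label{e:asym}
\hat T_z(k)\sim\frac{A_0}{1-z+K[1-\hat D(k)]}\qquad\text{as }k\to0,\ z\nearrow1.
\end{equation}
For small $k\ne0$, the limit $\lim_{z\nearrow1}\hat T_z(k)$ is a version of $\hat\tau(k)$, and $\hat\tau(k)[1-\hat D(k)]\to A_0/K$ as $k\to0$. In case {\rm(b)} we have $K=p_cA_0$.
\end{theorem}

Assumption~T says that $\hat\tau^3$ is integrable, so Theorem~\ref{t:two} has the following consequence.

\begin{corr}[Dimensions in which the triangle condition fails]\label{c:dim}
Under Assumption A, the triangle condition fails when $d\le3\alpha$, except possibly in case {\rm(b)} with $\alpha=2$ and $d=6$. In particular, it fails for nearest-neighbor percolation on $\Z^6$.
\end{corr}

\subsection{Discussion}
\paragraph{\it Finite-range models}
Blanc-Renaudie and Hutchcroft \cite{BRH} have determined the scaling limit of entire critical clusters, together with the equivalence of the pivotal, chemical and resistance distances. They treat finite-range models in $d>6$ that satisfy pointwise two-point asymptotics and a two-blob mixing property, both of which they obtain from the lace expansion. See also Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS1,CCHS2}. For those models, Brownian behavior of long connections and the equivalence of distances are due to these authors. What is new here is that Assumption~T suffices, that long-range models are covered, and that one may condition on the exact number of pivotal bonds.

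Blanc-Renaudie \cite{BR} has developed a renormalization method for the two-point function that also does not require a small triangle. We have not compared his hypotheses with Assumption~T in detail, and we claim no priority for the finite-range two-point statements that his results cover.

\smallskip\paragraph{\it Long-range models}
Hutchcroft \cite{Hut25} proves superprocess limits for long-range clusters viewed as measures. For pointwise two-point asymptotics of spread-out models, see Chen and Sakai \cite{CS15,CS19}. To our knowledge, convergence of the backbone as a process was open for long-range models with $3\alpha<d\le6\alpha$.

\smallskip\paragraph{\it Origin of the tools}
The basic expansion step is that of Hara and Slade \cite{HS}, and its version with pivotal counts comes from \cite{HHHM}. Lemma~\ref{l:glue} adapts the separation argument of Aizenman and Newman \cite{AN}. Lemma~\ref{l:diag} is a generalized H\"older inequality of the kind studied by Avram and Brown \cite{AvB}. Lemma~\ref{l:scales} uses Wiener's device for localizing functions with non-negative Fourier coefficients. Lemma~\ref{l:osc} is an averaged form of the chaining argument in \cite[Theorem 10.3]{Bil}.

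\smallskip\paragraph{\it What is not proved}
We do not verify Assumption~T for any new model. In particular, the nearest-neighbor case with $7\le d\le10$ is reduced to the triangle condition, but is not settled. We obtain neither rates of convergence nor pointwise asymptotics for $\tau$.

\subsection{Overview}
Section~\ref{s:outline} reduces Theorem~\ref{t:main} to three propositions. Section~\ref{s:prel} contains a general diagrammatic bound and introduces the transfer operator. Section~\ref{s:liou} proves the Liouville theorem, and Section~\ref{s:le} derives the lace expansion. Theorem~\ref{t:two} is proved in Section~\ref{s:ir}, the three propositions in Section~\ref{s:proc}, and Theorem~\ref{t:set} in Section~\ref{s:set}. Sections~\ref{s:prel}--\ref{s:set} each use only what precedes them.

\subsection{Notation}
Assumptions A and T are in force from now on. We write $\Lambda_r=[-r,r]^d\cap\Z^d$, $J=p_cD$ and $\tJ=J/(1-J)$. Assumption~T forces $\max J<1$, so $\tJ\le CD$. It also excludes the nearest-neighbor model on $\Z$. Constants $c,C$ may change from line to line.

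We use the Harris and BK inequalities \cite{Gri}, and the following standard facts. For $p<p_c$ we have $\chi(p)<\infty$ \cite{AB}, and the two-point function has a non-negative Fourier transform \cite{AN}. Moreover, $\chi(p)\to\infty$ as $p\nearrow p_c$ \cite{AN}. Under Assumption~T, all clusters at $p_c$ are a.s.\ finite \cite{BA}.

\section{Outline of the proof of Theorem \ref{t:main}}\label{s:outline}
The first proposition lets us pass from $X_n$ to $Y_n$. By ``the first $j$ beads'' we always mean these beads together with the pivotal bonds leaving them.

\begin{prop}[The IIC and finite clusters]\label{p:iic}
The limit \eqref{e:iic} exists, and under $\Piic$ the cluster of $0$ is an infinite string of finite beads. For each $\delta\in(0,1)$, the total variation distance between the laws of the first $\lfloor(1-\delta)n\rfloor$ beads under $\Piic$ and $\P_n^*$ tends to $0$.
\end{prop}

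\subsection{Finite-dimensional distributions}
We identify the limit at independent geometric times.

\begin{prop}[Finite-dimensional distributions]\label{p:fdd}
Fix $k_1,\dots,k_I\in\R^d$ and $\mu_1,\dots,\mu_I>0$. Let $N_0=0$, and let the increments $N_j-N_{j-1}$ be independent of each other and of the cluster, taking the value $m\ge0$ with probability proportional to $\e^{-\mu_jm/n}$. Then
\[
\lim_{n\to\infty}\Eiic\exp\Big(if_\alpha(n)\sum_{j=1}^Ik_j\cdot(S_{N_j}-S_{N_{j-1}})\Big)=\prod_{j=1}^I\frac{\mu_j}{\mu_j+K|k_j|^\alpha}.
\]
\end{prop}

\subsection{Tightness}
The same estimate will control both the pivotal process and the sausages.

\begin{prop}[Tightness]\label{p:tight}
The sequence $(X_n)$ is tight in $\mathbb D([0,\infty),\R^d)$, and $f_\alpha(n)\max_{i\le nT}\operatorname{diam}\Sa_i\to0$ in $\Piic$-probability for every $T>0$.
\end{prop}

\subsection{Proof of Theorem \ref{t:main} subject to Propositions \ref{p:iic}--\ref{p:tight}}
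Let $X$ be a subsequential limit of $X_n$. The variables $(N_j-N_{j-1})/n$ converge to independent exponential variables, and $X$ is a.s.\ continuous at their partial sums. So Proposition~\ref{p:fdd} gives the Laplace transform, in the lengths of the time intervals, of the joint characteristic function of the increments of $X$. By uniqueness of Laplace transforms and right-continuity, $X$ has the law of $K^{1/\alpha}B^{(\alpha)}$.

By Proposition~\ref{p:iic}, $Y_n$ has the same limit on $[0,1-\delta]$ for every $\delta$. The measure $\P_n^*$ is invariant under exchanging $0$ and $x$ and translating. The points $S_i'$ with $i\ge\lfloor(1-\delta)n\rfloor$ lie in the first $\delta n+2$ sausages of the reversed string. By Propositions~\ref{p:iic} and \ref{p:tight} and the convergence of $X_n$, it follows that $\sup_{t\ge1-\delta}|Y_n(t)-Y_n(1)|\to0$ in probability as $n\to\infty$ and then $\delta\to0$. Hence $Y_n$ converges on $[0,1]$.\qed

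\section{Diagrams and the transfer operator}\label{s:prel}

\subsection{A general bound on diagrams}
We give the torus $[-\pi,\pi)^d$ its normalized measure. For $f\ge0$ on $\Z^d$ and $q\in\{3/2,3\}$, let
\[
\|f\|_{[q]}=\inf\{\|\hat{\bar f}\|_{L^q}:\ \bar f\ge f\}.
\]
This quantity is countably subadditive. The Hausdorff--Young and H\"older inequalities give
\begin{equation}\label{e:norms}
\begin{gathered}
\|f\|_{[3/2]}\le\|f\|_{[3]}\le\|f\|_{3/2},\qquad\|f*f'\|_{[q]}\le\|f\|_1\|f'\|_{[q]},\\
\|f*f'\|_{[3/2]}\le\|f\|_{[3]}\|f'\|_{[3]}.
\end{gathered}
\end{equation}
For $p<p_c$, the cube of the $L^3$ norm of the Fourier transform of the two-point function is the triangle diagram. Taking a weak limit as $p\nearrow p_c$ gives $0\le\hat\tau\in L^3$. The Fej\'er means of $\hat\tau$ converge in $L^3$, and $\1\{|x|>R\}\le1-\prod_i(1-\sqrt d\,|x_i|/R)_+$. Therefore
\begin{equation}\label{e:epsR}
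\eps_R:=\big\|\tau\,\1\{|\cdot|>R/6\}\big\|_{[3]}\longrightarrow0\qquad\text{as }R\to\infty.
\end{equation}

A \emph{diagram} is a finite connected multigraph with a root $o$ and a symmetric function $f_e\ge0$ on each edge. Its \emph{value} is the sum of $\prod_ef_e(x_{e^+}-x_{e^-})$ over all placements of the vertices in $\Z^d$ with $x_o=0$. We call it a \emph{lace} if it becomes $3$-edge-connected upon adding an edge from $o$ to some other vertex $u$. To \emph{add an ear} is to subdivide edges by two new vertices, and to join both of these to a third new vertex.

\begin{lemma}[Diagrammatic bound]\label{l:diag}
The value of a lace, or of a lace with one ear added, is at most $\prod_e\|f_e\|_{[3]}$. For a lace without ear, any one factor may be replaced by $\|f_e\|_{[3/2]}$.
\end{lemma}

\begin{proof}
Replace each $f_e$ by a majorant. Multiplying by Fej\'er weights and using monotone convergence, we may assume finite supports. The value is then $\int\prod_e\hat f_e(l_e)$, where $(l_e)$ is a uniform torus-valued flow on the graph. If deleting an edge set leaves the graph connected, then the $l_e$ in that set are independent and uniform. By H\"older's inequality it thus suffices to partition the edges into three such sets. For the last claim, first subdivide the distinguished edge $e$ by a vertex $y$, and give each half the function $|\hat f_e|^{1/2}$. In the case of an ear, let $y$ be its middle vertex.

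Mark $o$, $u$ and $y$. We claim that every non-empty proper vertex set $U$ satisfies
\begin{equation}\label{e:cut}
\#\{\text{edges leaving }U\}+\#\{\text{marks in }U\}\ge3.
\end{equation}
If $U$ contains some but not all vertices of the original lace, this follows from $3$-edge-connectivity. If it contains all of them, it has two marks and an outgoing edge. If it contains none, it has two outgoing edges, and either it contains $y$ or it has a third one.

Suppose that deleting an edge set $S$ leaves $c\ge2$ components. Summing \eqref{e:cut} over them gives $2|S|+3\ge3c$. Hence $|S|\le3(|S|+1-c)$, which is also true when $c=1$. Now $|S|+1-c$ is the rank of $S$ in the cographic matroid. Edmonds' theorem \cite{Edm} states that a matroid in which $|S|\le3\operatorname{rank}(S)$ for all $S$ is a union of three independent sets. This is the required partition.
\end{proof}

\subsection{The transfer operator}
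In what follows, $A$ and $B$ denote finite subsets of $\Z^d$. Let $\C^A(x)$ and $\Piv^A(x,y)$ be the cluster and the number of pivotal bonds after the vertices of $A$ have been deleted. If $x\in A$, these are $\es$ and $\infty$. Note that $\Piv^A\ge\Piv^B$ when $B\subset A$. In each bead we choose, by a fixed rule, two bond-disjoint open paths from entrance to exit, and call them its \emph{rails}. Define
\begin{align*}
\beta_k(A)&=\sum_u\e^{ik\cdot u}\,\P(\Piv^A(0,u)=0),\\
Q_kf(A)&=\sum_{u,v}\tJ(v-u)\,\e^{ik\cdot v}\,\E\big[\1\{\Piv^A(0,u)=0\}\,f\big((A\cup\C^A(0))-v\big)\big].
\end{align*}
We omit the index when $k=0$. Thus $Q$ adds one bead and one bond, and recenters at the tip. We have $Q_k1=\hat\tJ(k)\beta_k$ and $\beta\le\|\tau\|_2^2$. Both $\beta_k$ and $Q_kf$ vanish on sets containing $0$.

We repeatedly use the following \emph{factorization}. Suppose that $(u,v)$ is open and pivotal for $0\conn x$ off $A$, and let $\C$ be the cluster of $0$ off $A$ when this bond is closed. Opening the bond changes the probability by the factor $\tJ(v-u)$. The rest of the cluster is $\C^{A\cup\C}(v)$, and given $\C$ it is determined by fresh bonds. By induction,
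\begin{align}
Q_k^n\beta_k(A)&=\sum_x\e^{ik\cdot x}\,\P(\Piv^A(0,x)=n),\label{e:Qn1}\\
Q^{n+1}f(A)&=\sum_{x,v}\tJ(v-x)\,\E\big[\1\{\Piv^A(0,x)=n\}f\big((A\cup\C^A(0))-v\big)\big].\label{e:Qn2}
\end{align}

A \emph{weight} is a non-increasing function $\lambda:\N\to[0,1]$, extended by $\lambda(\infty)=0$. Put $W_\lambda=\sum_x\E[\lambda(\Piv(0,x))]$. This sum can only decrease if $\Piv$ is replaced by $\Piv^A$. Let
\[
g=\tau\cdot(\tau*\tau),\qquad\sigma=\tau*g,\qquad\rho=(\delta_0+\tJ)*\tau*\tau*g,\qquad\langle\phi,A\rangle=\sum_{a\in A}\phi(a).
\]
By Assumption~T, $g$ is summable, so $\rho*\sigma$ has an integrable Fourier transform. Hence $\rho*\sigma$ is finite and vanishes at infinity. Note also that $\sigma\ge\tau$.

\begin{lemma}[First-moment bounds]\label{l:first}
For every weight $\lambda$ and all $B\subset A$,
\begin{align}
\sum_x\E\big[\lambda(\Piv^B(0,x));\ \Piv^A(0,x)\ne\Piv^B(0,x)\big]&\le CW_\lambda\langle\sigma,A\setminus B\rangle,\label{e:f1}\\
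\sum_x\E\big[\lambda(\Piv(0,x));\ a\in\C(0),\ d_{\rm chem}(0,a)\ge m\big]&\le CW_\lambda\,\rho_m(a),\label{e:f2}
\end{align}
where $\rho_m\le3\tau*\tau*g$ and $\rho_m\to0$ pointwise. The bounds also hold, with the same $\sigma$ and $\rho_m$, when the expectations and $W_\lambda$ are taken at $p<p_c$.
\end{lemma}

\begin{proof}
On the event in \eqref{e:f1}, some $a\in A\setminus B$ lies on a rail of some bead off $B$. Factorize at the exit $u$ of that bead. The part beyond $u$ contributes at most $\lambda(0)+\|\tJ\|_1W_\lambda\le CW_\lambda$. By the BK inequality, the part up to $u$ contributes at most $\sum_{t,u}\tau(t)\tau(a-t)\tau(u-a)\tau(u-t)=\sigma(a)$.

For \eqref{e:f2}, factorize at the exit of the bead containing $a$. Inside that bead, $a$ is joined to a point $w$ on a rail. This gives $(\tau*g*\tau)(a)$. One of the paths from $0$ to $t$, from $t$ to $w$ and from $w$ to $a$ has at least $m/3$ bonds. Let $\rho_m$ be the sum of the three bounds with this restriction. It tends to $0$ by dominated convergence, because clusters are finite.
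\end{proof}

We call $f$ \emph{harmonic} if $Qf=f$. For $p<p_c$, let $h^p(A)=\chi(p)^{-1}\sum_x\P_p(0\conn x\text{ off }A)$.

\begin{lemma}[A harmonic function]\label{l:h}
Every pointwise subsequential limit $h$ of $h^p$ as $p\nearrow p_c$ is harmonic, and satisfies $0\le h\le h(\es)=1$ and
\[
0\le h(B)-h(A)\le\langle\tau,A\setminus B\rangle\quad(B\subset A),\qquad h(A)\ge J(e)h(A-e)\quad(0\notin A,\ e\in\Z^d).
\]
\end{lemma}

\begin{proof}
The two inequalities follow from the BK and Harris inequalities. Factorization gives $h^p=\beta^{(p)}/\chi(p)+Q^{(p)}h^p$, where $\beta^{(p)}$ and $Q^{(p)}$ are defined at $p$. The kernel $Q^{(p)}(A,\cdot)$ converges to $Q(A,\cdot)$ in $\ell^1$. Indeed, the probability of each finite cluster is continuous in $p$. Clusters that leave $\Lambda_r$ contribute at most $C\sum_u\P(\Piv(0,u)=0,\ \C(0)\not\subset\Lambda_r)$, which tends to $0$ as $r\to\infty$.
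\end{proof}

We fix one such $h$. It will turn out to be unique.

\section{A Liouville theorem}\label{s:liou}

\subsection{Gluing}
Fix a finite symmetric generating set $E_0\subset\operatorname{supp}D$ with $|E_0|\ge4$. Let $\dist$ be its word metric, and let $A^{[r]}=\{x:\dist(x,A)\le r\}$. We call $\varphi\ge0$ \emph{admissible} if there are $c,C>0$ such that
\begin{equation}\label{e:adm}
\varphi(A)\ge c-C\langle\sigma,A\rangle\ \text{ for all }A,\qquad\varphi(A)\ge c\,\varphi(A-e)\ \text{ if }0\notin A,\ e\in E_0.
\end{equation}
The function $h$ is admissible, and so is the minimum of two admissible functions.

\begin{lemma}[Gluing]\label{l:glue}
Let $\varphi$ be admissible and $r\ge0$. There are $m\in\N$ and $c>0$ such that, for all weights $\lambda$ with $W_\lambda<\infty$,
\[
\sum_{x,v}\E\Big[\lambda\big((\Piv(0,x)-m)_+\big)\,\1\{\dist(v,x)=\dist(v,\C(0))=r+1\}\,\varphi(\C(0)^{[r]}-v)\Big]\ge cW_\lambda.
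\]
\end{lemma}

\begin{proof}
Write $\C=\C(0)$, and consider the measure $\sum_x\E[\lambda(\Piv(0,x));\,\cdot\,]$, which has mass $W_\lambda$. By \eqref{e:f2}, the integral of $\langle\sigma,\C^{[r]}-y\rangle$ is at most $CW_\lambda\sum_{e\in\{0\}^{[r]}}(\rho*\sigma)(y-e)$. Since $\sigma(0)\ge1$, we can therefore fix $y$, independently of $\lambda$, such that $y\notin\C^{[r]}$ and $\varphi(\C^{[r]}-y)\ge c/2$ outside a set of mass $W_\lambda/3$.

Follow a fixed $E_0$-path from $y$ to $0$, and let $v$ be the vertex just before it first enters $\C^{[r]}$. Then $\varphi(\C^{[r]}-v)\ge c'$ by \eqref{e:adm}, and some $u\in\C$ has $\dist(v,u)=\dist(v,\C)=r+1$. This $u$ lies in a fixed finite set $U$. By \eqref{e:f2}, we can choose $m$ such that all points of $U\cap\C$ are within graph distance $m$ of $0$, outside a further set of mass $W_\lambda/3$. On what remains, $\Piv(x,u)\le\Piv(x,0)+m$. Hence
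\[
\sum_{u\in U}\sum_{x,v}\E\Big[\lambda\big((\Piv(x,u)-m)_+\big)\1\{\dist(v,u)=\dist(v,\C(u))=r+1\}\varphi(\C(u)^{[r]}-v)\Big]\ge\frac{c'W_\lambda}3.
\]
By translation invariance, the sum for each fixed $u$ equals the sum in the lemma.
\end{proof}

For $r=0$, the sum in the lemma is at most $C\sum_n\lambda((n-m)_+)Q^{n+1}\varphi(\es)$, by \eqref{e:Qn2}. Take $\varphi=h$ and $\lambda=\1_{[0,N]}$, for which $W_\lambda<\infty$ by \eqref{e:Qn1}. Since $Q^nh(\es)=1$, we get $W_\lambda\le C(N+1)$. In the other direction, $Q^n1(\es)\ge Q^nh(\es)=1$. Thus
\begin{equation}\label{e:chi}
\hat T_z(0)\asymp(1-z)^{-1}\qquad(0\le z<1).
\end{equation}
Define
\[
\M_z=(1-z)\sum_{n\ge0}z^nQ^n,\qquad\|f\|_*=\sup_{N\ge1}\frac1N\sum_{n<N}Q^n|f|(\es).
\]
Then $\|1\|_*<\infty$, and $\M_z1(A)\le C$ uniformly in $z$ and $A$. Taking $\lambda(n)=z^n$ in Lemma~\ref{l:glue} gives
\begin{equation}\label{e:pos}
\liminf_{z\nearrow1}\M_z\varphi(\es)>0\qquad\text{for every admissible }\varphi.
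\end{equation}
We also have
\begin{equation}\label{e:contr}
\|\M_zf\|_*\le2\|f\|_*.
\end{equation}
Indeed, the coefficients of the powers of $Q$ in $N^{-1}\sum_{n<N}Q^n\M_z$ are bounded by a non-increasing sequence with sum at most $2$. So \eqref{e:contr} follows by summation by parts.

\subsection{Quasi-local functions}
A function of $A$ is \emph{local} if it depends only on $A\cap\Lambda_r$, for some $r$. A function $f$ with values in a normed space is \emph{quasi-local} if, for each $\eps>0$, there are a local $f_\eps$ and $\phi\ge0$ with $\sum_a\phi(a)\rho(a)\le\eps$ such that
\[
|f(A)-f_\eps(A)|\le\eps+\langle\phi,A\rangle\qquad\text{for all }A.
\]
This class is closed under linear combinations and under composition with Lipschitz maps. It contains every $f$ with $|f(A)-f(B)|\le C\langle\sigma,A\setminus B\rangle$ for $B\subset A$, and in particular $h$.

For every weight $\lambda$ and every $\phi\ge0$ we have
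\begin{equation}\label{e:mean}
\sum_{n\ge0}\lambda(n)\,Q^{n+1}\langle\phi,\cdot\rangle(A)\le(CW_\lambda+C_A)\sum_a\phi(a)\rho(a),\qquad C_\es=0.
\end{equation}
To see this, use \eqref{e:Qn2}. For the points of $\C^A(0)$, drop the restriction to $A^c$ and apply \eqref{e:f2} with the roles of $0$ and $x$ exchanged. The points of $A$ contribute at most $\sum_{a'\in A}\sum_a\phi(a)(\tau*\tJ)(a'-a)$, and $(\tau*\tJ)(a'-a)\le\rho(a)/\tau(a')$ by the Harris inequality. It follows from \eqref{e:mean} that, for quasi-local $f$ and every $A$,
\begin{equation}\label{e:approx}
\|f-f_\eps\|_*\le C\eps,\qquad\limsup_{z\nearrow1}\M_z|f-f_\eps|(A)\le C\eps.
\end{equation}

\begin{lemma}[Limits of means]\label{l:lim}
Let $s$ be quasi-local with $0\le s\le L$. Every sequence $z\nearrow1$ has a subsequence along which $\M_zs$ converges, pointwise and in $\|\cdot\|_*$, to a harmonic function $\varphi$ such that
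\begin{itemize}
\item[(i)] $|\varphi(A)-\varphi(B)|\le CL\langle\sigma,A\setminus B\rangle$ for $B\subset A$;
\item[(ii)] $\varphi(A)\ge J(e)\varphi(A-e)$ if $0\notin A$;
\item[(iii)] $\varphi(A)\le C_A\varphi(\es)$.
\end{itemize}
\end{lemma}

\begin{proof}
The constants in (i)--(iii) will not depend on $s$. So by \eqref{e:contr}, \eqref{e:approx} and a diagonal argument, we may assume that $s$ depends only on $A\cap\Lambda_r$. Since $\M_zs\le CL$, pointwise subsequential limits exist. They are harmonic because $\M_zs=(1-z)s+zQ\M_zs$. By \eqref{e:Qn2},
\[
\M_zs(A)=(1-z)s(A)+(1-z)z\sum_{x,v}\tJ(v-x)\,\E\big[z^{\Piv^A(0,x)}s\big((A\cup\C^A(0))-v\big)\big].
\]

(i) Compare this formula for $A$ and for $B$. The event $\Piv^A(0,x)\ne\Piv^B(0,x)$ contributes at most $CL\langle\sigma,A\setminus B\rangle$, by \eqref{e:f1}. Otherwise, the two values of $s$ agree unless some point of $v+\Lambda_r$ is joined to $A\setminus B$ by an open path, possibly trivial, that avoids $\C^A(0)$. Conditioning on $\C^A(0)$ gives
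\[
|\M_zs(A)-\M_zs(B)|\le(1-z)L+CL\langle\sigma,A\setminus B\rangle+L\langle\phi_z,A\setminus B\rangle,
\]
where $\phi_z=(1-z)T_z*\tJ*\1_{\Lambda_r}*\tau$. We have $\phi_z\le C_r(1-z)$, which proves (i). Moreover $\sum_a\phi_z(a)\rho(a)\to0$, since $(1-z)T_z$ has bounded mass and tends to $0$ pointwise, while $\tau*\rho$ vanishes at infinity. Now take $B=A\cap\Lambda_R$ with $R$ large and use \eqref{e:mean}. This shows that pointwise convergence implies convergence in $\|\cdot\|_*$.

(ii) Write $\M_zs(A-e)$ in terms of connections from $e$ off $A$, and open the bond $\{0,e\}$. This costs at most a factor $J(e)$ in probability, and adds at most one pivotal bond. It changes the value of $s$ only if $\C^A(0)$ differs from $\C^A(e)$ and meets $v+\Lambda_r$. By the BK inequality, that event contributes at most $C_rL(1-z)\|\tau\|_2^2$. Hence $\M_zs(A)\ge zJ(e)\M_zs(A-e)-O(1-z)$.

(iii) If $0\in A$, then $\varphi(A)=0$. Otherwise, condition on all bonds touching $A$ being closed. This event has positive probability and is independent of $\C^A(0)$, and on it $\C(0)=\C^A(0)$. The terms in which $A$ meets $v+\Lambda_r$ contribute $O(1-z)$.
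\end{proof}

\begin{prop}[Liouville theorem]\label{p:liou}
Let $f$ be complex-valued and quasi-local.
\begin{itemize}
\item[(a)] If $Qf=f$, then $f=f(\es)h$.
\item[(b)] If $\zeta Qf=f$ with $|\zeta|=1$ and $\zeta\ne1$, then $f=0$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We may assume that $f$ is real and, after subtracting a multiple of $h$, that $f(\es)=0$. The positive and negative parts satisfy $f_\pm\le Qf_\pm$. So $Q^nf_\pm$ increases to a limit $\bar f_\pm=\lim_z\M_zf_\pm$, which is finite by \eqref{e:approx}, and $\bar f_+-\bar f_-=f$. Put $\kappa=\bar f_+(\es)=\bar f_-(\es)$. By \eqref{e:approx}, for every $A$,
\begin{equation}\label{e:trunc}
\lim_{L\to\infty}\limsup_{z\nearrow1}\M_z(|f|-L)_+(A)=0.
\end{equation}

Suppose that $\kappa>0$. For large $L$, Lemma~\ref{l:lim} applied to $f_\pm\wedge L$ gives limits $\varphi_\pm\le\bar f_\pm$ with $\varphi_\pm(\es)\ge\kappa/2$. By (i) and (ii) these are admissible. So \eqref{e:pos} gives $\liminf_z\M_z(\bar f_+\wedge\bar f_-)(\es)>0$. But $\bar f_+\wedge\bar f_-=\bar f_+-f_+$ and $\bar f_+$ is harmonic, so that $\M_z(\bar f_+\wedge\bar f_-)(\es)=\kappa-\M_zf_+(\es)\to0$. This is a contradiction.

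Hence $\kappa=0$. By Lemma~\ref{l:lim}(iii), $\M_z(|f|\wedge L)\to0$ pointwise for every $L$. By \eqref{e:trunc}, $|f|\le\M_z|f|\to0$.

(b) Now $|f|\le Q|f|$, so $Q^n|f|$ increases to $\lim_z\M_z|f|$. The limits in Lemma~\ref{l:lim} are harmonic and quasi-local, so by (a) they are multiples of $h$. By \eqref{e:trunc}, the same is true of $\lim_z\M_z|f|$. If $f\ne0$, we can therefore normalize $f$ so that
\begin{equation}\label{e:sat}
|f|\le h,\qquad\M_z(h-|f|)(\es)\to0.
\end{equation}
Given $A$, choose $|\xi|=1$ with $\xi f(A)=|f(A)|$. For every $j$ we have $(h-|f|)(A)=Q^j[h-\operatorname{Re}(\xi\zeta^jf)](A)$, and the function in brackets is non-negative. So if $Q^{r-1}(A,A')\ge c$ and $Q^r(A,A')\ge c$ for some set $A'$, then
\begin{equation}\label{e:phase}
2(h-|f|)(A)\ge c\,(2-|1+\zeta|)\,h(A').
\end{equation}

Take $r=3|E_0|$, and let $x$, $v$ and $\C=\C(0)$ be as in Lemma~\ref{l:glue}. Any geodesic $x=w_0,\dots,w_{r+1}=v$ uses some step $e$ at least four times, and we reorder it so that it starts with four such steps. Note that $\dist(w_i,\C)=i$. Choose $e'\in E_0\setminus\{\pm e\}$. The points $w_2+e'$ and $w_3+e'$ lie in $\C^{[r]}\setminus\C$ and are not on the geodesic. Let
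\[
A=\C-w_1,\qquad A'=\big(\C\cup\{w_1,\dots,w_r,w_2+e',w_3+e'\}\big)-v.
\]
We can reach $A'$ from $A$ with $r$ beads, by following the geodesic and attaching the two extra points to $w_2$ as a dangling path. We can also reach it with $r-1$ beads, by making the cycle $w_2,w_3,w_3+e',w_2+e'$ into a single bead. Both routes have weight bounded below, uniformly in $\C$. So \eqref{e:phase} gives $(h-|f|)(\C-w_1)\ge c\,h(\C^{[r]}-v)$.

Insert this in Lemma~\ref{l:glue}, with $\varphi=h$ and $\lambda(n)=z^n$. For each $x$ there are boundedly many $v$, and $w_1-x\in E_0$. By \eqref{e:Qn2} we obtain $\liminf_z\M_z(h-|f|)(\es)>0$, which contradicts \eqref{e:sat}.
\end{proof}

In particular, the limit in Lemma~\ref{l:h} is unique, so $h^p\to h$.

\section{A lace expansion without a small parameter}\label{s:le}

\subsection{Derivation of the expansion}
For $|z|<1$, define
\[
F(A)=\sum_x\e^{ik\cdot x}\E[z^{\Piv^A(0,x)}],\quad G=F(\es)=\hat T_z(k),\quad H=F-G,\quad Z=1+z\hat\tJ(k)G.
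\]
By \eqref{e:chi}, $F$ is bounded in $A$. By \eqref{e:Qn1}, $F=\beta_k+zQ_kF$, that is,
\begin{equation}\label{e:ren}
G+H=\beta_kZ+zQ_kH.
\end{equation}

Let $B\subset A$. If $\Piv^B(0,u)=i<\infty$, consider the beads of this connection off $B$, put $\omega_j=z^{\Piv^A(t_j,u_j)}$, and let
\[
U_{B,A}(u)=z^i\,\omega_0\cdots\omega_{i-1}(1-\omega_i).
\]
Otherwise let $U_{B,A}(u)=0$. Thus $U_{B,A}(u)$ is a sum of at most two signed monomials in $z$, and it vanishes unless a rail of the last bead meets $A\setminus B$. Define
\begin{align*}
e_{B,A}&=\sum_u\e^{ik\cdot u}\E[U_{B,A}(u)],\\
\K_{B,A}f&=z\sum_{u,v}\tJ(v-u)\e^{ik\cdot v}\,\E\big[U_{B,A}(u)f\big((B\cup\C^B(0))-v\big)\big].
\end{align*}
If $\Piv^B(0,x)=n$, then $z^{\Piv^A(0,x)}=z^n\omega_0\cdots\omega_n$. Write $1-\omega_0\cdots\omega_n=\sum_i\omega_0\cdots\omega_{i-1}(1-\omega_i)$, and factorize the $i$th term at the exit of bead $i$. This gives
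\begin{equation}\label{e:step}
F(B)-F(A)=e_{B,A}+\K_{B,A}F=e_{B,A}Z+\K_{B,A}H.
\end{equation}

Let $\Lambda=\Lambda_R$, with $R$ to be chosen. We use \eqref{e:step} in two ways. For $B=\es$ we denote the resulting function and operator by $e_0$ and $\K_0$. For $B=A\cap\Lambda$ we denote them by $e_1$ and $\K_1$. With $Pf(A)=f(A\cap\Lambda)$,
\[
H=-e_0Z-\K_0H,\qquad H=PH-e_1Z-\K_1H.
\]
The operator $\K_1$ sees only distant points of $A$, and will be small. The operator $\K_0$ forgets $A$, which keeps the number of diagrams under control. We alternate the two identities, and obtain
\begin{equation}\label{e:exp}
H(A)=\hat\pi_*(A)Z+\sum_{\es\ne B\subset\Lambda}\hat\pi_B(A)H(B),
\end{equation}
where
\[
\hat\pi_*=\sum_{N\ge0}(\K_0\K_1)^N(\K_0e_1-e_0),\qquad\hat\pi_B=-\sum_{N\ge0}(\K_0\K_1)^N\K_0\1\{\,\cdot\cap\Lambda=B\}.
\]
Convergence is proved below. Note that $\hat\pi_*(\es)=\hat\pi_B(\es)=0$.

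\subsection{Bounds on the lace-expansion coefficients}
All these quantities have the form $\hat c(k,z)=\sum_{x,n}c(x,n)\e^{ik\cdot x}z^n$ for a real array $c$. Let $m$ denote either $|x|$ or one of the functions $m_k(x)=|1-\e^{ik\cdot x}|$. These are all subadditive. Let $\tau^{\le M}(x)$ and $\tau^{>M}(x)$ be the probabilities that there is an open self-avoiding path from $0$ to $x$ with at most $M$ bonds and with more than $M$ bonds, respectively. Put
\[
\Omega(m)=\|m^2\tau\|_{[3/2]}+\|m^2D\|_{3/2},\qquad\Theta(M)=\big\||x|^2\tau^{\le M}\big\|_{[3]}+M\big\||x|^2\tau^{>M}\big\|_{[3/2]}.
\]
Let $\mathfrak A$ be the class of real arrays $c$ such that, with a constant independent of $m$ and $M$,
\begin{align}
\sum_{x,n}|c(x,n)|(1+n)&\le C,\label{e:w1}\\
\sum_{x,n}|c(x,n)|\,m(x)^2&\le C\,\Omega(m),\label{e:w2}\\
\sum_{x,n}|c(x,n)|\,|x|^2(n\wedge M)&\le C\big(1+\Omega(|\cdot|)+\Theta(M)\big)\quad\text{in case (a)}.\label{e:w3}
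\end{align}
By subadditivity of the weights, $\mathfrak A$ is an algebra under convolution. It is also invariant under the lattice symmetries.

\begin{prop}[Bounds on the coefficients]\label{p:coef}
For sufficiently large $R$, the identity \eqref{e:exp} holds for $|z|<1$. For each $A$, and for $\pi\in\{\pi_*,\pi_B\}$, the arrays of $\hat\pi(A)$, $zQ_k\hat\pi(A)$ and $\beta_k(A)$ belong to $\mathfrak A$. The map $A\mapsto\pi(A)\in\ell^1(\Z^d\times\N)$ is quasi-local.
\end{prop}

\begin{proof}
\emph{Levels.} Each term is a nested expectation over independent configurations, which we call levels $1,\dots,N$. Odd levels come from $e_0$ or $\K_0$, and even levels from $e_1$ or $\K_1$. A factor $Q_k$ in front adds a level $0$, and $\beta_k$ consists of level $0$ only. Level $j$ has a root $v_{j-1}$, a cluster $\C_j$ and an exit $u_j$. It is joined to the next root by a factor $\tJ(v_j-u_j)$.

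For the term not to vanish, a rail of the last bead of level $j\ge1$ must contain a point $a_j$ of the set being tested. For $j=1$ this set lies in $A\cup\C_0$. For even $j$ it lies in $\C_{j-1}\setminus(v_{j-1}+\Lambda)$. For odd $j\ge3$ it lies in $\C_{j-1}\cup\C_{j-2}$.

\emph{Figures.} In level $j\ge1$, select an open path from the root to the entrance $t$ of the last bead, together with the two rails. These form four bond-disjoint \emph{lines}: from $v_{j-1}$ to $t$, from $t$ to $a_j$, from $a_j$ to $u_j$, and from $t$ to $u_j$. Level $0$ has only its two rails. For each later point $a_i$ that is required to lie in $\C_j$, add a \emph{link}. This is an open path of level $j$ from $a_i$ until it first meets the lines already selected, one of which it subdivides. Each level receives at most two links, so it has at most eight lines.

Apply the BK inequality in each level, and merge each factor $\tJ$ with the line that follows it. The term is then bounded by $2^N$ times the sum of at most $C^N$ diagrams, each with $O(N)$ edges that carry $\tau$ or $\tJ*\tau$.

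Three degenerate cases fit the same pattern if we allow edges carrying $\delta_0$. A missing level $0$ is one with $u_0=0$. If $a_1\in A$, its link is an edge from $0$ that carries the indicator of $A\cup(-A)$. Finally, the last factor in $\hat\pi_B$ forces a point of $\C_N$ to lie in $v_N+\Lambda$, because $B\ne\es$. We treat it as one more level, with $t=a_{N+1}=u_{N+1}$ and first edge $\tJ*\1_\Lambda$. These cases cost a single factor $C_{A,R}$.

\emph{The diagrams are laces.} Add an auxiliary edge from the last exit to $0$. For level $0$ alone this gives three parallel edges. Adding a level has the following effect. We subdivide the auxiliary edge and one other edge, and join the two new vertices. We then replace the new vertex on the auxiliary edge by the triangle $t,a_j,u_j$. Both operations preserve $3$-edge-connectivity. So Lemma~\ref{l:diag} applies.

\emph{Smallness.} For even $j$ we have $|a_j-v_{j-1}|>R$. The route from $v_{j-1}$ through $t$ to $a_j$ consists of at most four lines, or six if an ear is added. One of them has displacement greater than $R/6$, so its norm may be replaced by $C\eps_R$, with $\eps_R$ as in \eqref{e:epsR}. We give up this gain in the level that carries a spatial weight, if there is one. The unweighted sum is thus at most $C_{A,R}C^N\eps_R^{N/2-2}$, with $C$ independent of $R$. We fix $R$ so large that this, and its weighted versions below, decay exponentially in $N$. The same bound shows that the remainder $(\K_0\K_1)^NH$ tends to $0$, which proves \eqref{e:exp}.

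\emph{The weight $n$.} The exponent $n$ is at most $N+1$ plus the exponents of the monomials chosen from the factors $U$. Each such exponent is at most the length of a self-avoiding open path $\gamma$ from the root of its level to $t$ or to $u_j$. Indeed, one obtains $\gamma$ by crossing each bead that contributes a factor $\omega_i$ along a path off the tested set. Every vertex $y$ of $\gamma$ lies on a possibly trivial subpath of $\gamma$ that has both ends on the selected lines and shares no bond with them. Summing over $y$, we bound the exponent by a sum of diagrams with one ear. Lemma~\ref{l:diag} gives \eqref{e:w1}.

\emph{The weight $m^2$.} The total displacement $x$ is a sum of $O(N)$ displacements $x_e$ of lines and bonds, so $m(x)^2\le CN\sum_em(x_e)^2$. The weighted edge then carries $m^2\tau$, $\tJ*(m^2\tau)$, $(m^2\tJ)*\tau$ or $(m^2\tJ)*\1_\Lambda$. By \eqref{e:norms}, each of these has $[3/2]$-norm at most $C_R\Omega(m)$. The last claim of Lemma~\ref{l:diag} gives \eqref{e:w2}.

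\emph{The weight $|x|^2(n\wedge M)$.} Distribute $|x|^2$ in the same way, and distinguish three cases.
\begin{itemize}
\item If the weighted line has more than $M$ bonds, use $n\wedge M\le M$ and the $[3/2]$-norm of $|x|^2\tau^{>M}$.
\item If it has at most $M$ bonds, use $n\wedge M\le n$ and add an ear as above. The ear cuts the line into at most three pieces, each with at most $M$ bonds. Move the weight to one of them, and use the $[3]$-norm of $|x|^2\tau^{\le M}$.
\item If the weight falls on a bond, add an ear and use $\||x|^2\tJ\|_1<\infty$.
\end{itemize}
This gives \eqref{e:w3}.

\emph{Quasi-locality.} Level $1$ is of type $0$, so $A$ enters $\pi(A)$ only through $U_{\es,A}(u)$. Thus $\pi(A)=\sum_u\E[U_{\es,A}(u)*\xi_u]$, where $\xi_u$ is an array that depends on $\C(0)$ but not on $A$. Let $E_{a,u}$ be the event that $a$ lies on a rail of the last bead of $0\conn u$, and put $\phi(a)=\sum_u\E[\1_{E_{a,u}}\|\xi_u\|_1]$. Then $\sum_a\phi(a)\rho(a)$ is bounded by the diagrams above, with $\rho$ on the link of $a_1$. It is finite because $\|\rho\|_{[3/2]}<\infty$. Since $U_{\es,A}(u)$ depends only on $A\cap\C(0)$, for all $r$ and $r'$,
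\[
\|\pi(A)-\pi(A\cap\Lambda_{r'})\|_1\le4\langle\phi,A\setminus\Lambda_r\rangle+4\sum_{a\in\Lambda_r}\sum_u\E\big[\1_{E_{a,u}}\1\{\C(0)\not\subset\Lambda_{r'}\}\|\xi_u\|_1\big].
\]
Take $r$ large, and then $r'$ large.
\end{proof}

\subsection{Solving the linear system}
We now regard $G$, $Z$ and $H_B$, for $\es\ne B\subset\Lambda$, as scalar unknowns, and put $\tilde H=\hat\pi_*Z+\sum_B\hat\pi_BH_B$. By \eqref{e:ren} and \eqref{e:exp}, the true values, with $H_B=H(B)$, satisfy
\begin{equation}\label{e:sys}
\tilde H(B)=H_B\quad(\es\ne B\subset\Lambda),\qquad G+\tilde H(A)=\beta_k(A)Z+zQ_k\tilde H(A)\quad(\text{all }A).
\end{equation}
This is an infinite family of linear equations in finitely many unknowns, with coefficients in $\mathfrak A$. It makes sense for $|z|\le1$.

\begin{prop}[Ornstein--Zernike equation]\label{p:oz}
There are $\nn,\dd\in\mathfrak A$, invariant under the lattice symmetries, such that $\hat\dd(0,1)\ne0$ and $\hat\dd\,G=\hat\nn\,Z$ for all $k$ and $|z|<1$. The same holds for each $H(B)$ in place of $G$, with arrays that need not be symmetric.
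\end{prop}

\begin{proof}
Take $(k,z)=(0,1)$ and a solution of \eqref{e:sys} with $Z=0$. The function $f=G+\tilde H$ is quasi-local, and $Qf-f=G\cdot Q1$. By \eqref{e:approx},
\[
\M_z(Qf-f)(\es)=\frac{1-z}z\big(\M_zf(\es)-f(\es)\big)\to0,
\]
whereas $\M_zQ1(\es)\ge1$. So $G=0$. Then $f$ is harmonic with $f(\es)=0$, so $f=0$ by Proposition~\ref{p:liou}(a). Hence all $H_B$ vanish.

We can therefore choose a square subsystem for the unknowns $G$ and $H_B$ whose determinant is non-zero at $(0,1)$. Cramer's rule gives the claimed identities. Since the true $G$ and $Z$ are symmetric in $k$, we may average the identity for $G$ over the lattice symmetries.
\end{proof}

Since $\hat T_z(0)\to\infty$, we must have $\hat\nn(0,1)\hat\tJ(0)=\hat\dd(0,1)\ne0$. So near $(k,z)=(0,1)$,
\begin{equation}\label{e:Psi}
\hat T_z(k)=\frac1{\Psi(k,z)},\qquad\Psi(k,z):=\frac{\hat\dd(k,z)}{\hat\nn(k,z)}-z\hat\tJ(k),\qquad\Psi(0,1)=0.
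\end{equation}
For real $z$ the function $\Psi$ is real. By \eqref{e:w1}, $\Psi$ and $\partial_z\Psi$ are jointly continuous up to $z=1$. By \eqref{e:chi}, $\partial_z\Psi(0,1)=-1/A_0$ for some $A_0\in(0,\infty)$. Let $\nu_n(A)=Q^n\beta(A)$.

\begin{prop}[Renewal theorem]\label{p:ren}
We have $\big\|\sup_{n\ge M}|\nu_n-A_0h|\big\|_*\to0$ as $M\to\infty$. In particular, $\nu_n(\es)\to A_0$.
\end{prop}

\begin{proof}
Take $k=0$. We claim that near each point $\zeta$ of the unit circle, $(1-z)G$ and the $(1-z)H(B)$ are quotients of absolutely convergent power series whose denominators do not vanish at $\zeta$.

For $\zeta=1$, the series $\hat\dd-z\hat\tJ(0)\hat\nn$ vanishes at $1$ and satisfies \eqref{e:w1}. So it equals $(1-z)b(z)$ with $b$ absolutely convergent, and $b(1)\ne0$ by \eqref{e:chi}. Then $(1-z)G=\hat\nn/b$ and $(1-z)Z=\hat\dd/b$, and the claim follows from Proposition~\ref{p:oz}.

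For $\zeta\ne1$, substitute $Z=1+z\hat\tJ(0)G$ in \eqref{e:sys}. A solution of the associated homogeneous system at $z=\zeta$ gives a quasi-local $f=G+\tilde H$ with $f=\zeta Qf$. By Proposition~\ref{p:liou}(b) it is zero. So Cramer's rule again proves the claim.

We now use Wiener's theorems \cite[Chapter VI]{Zyg}. A function on the circle has an absolutely convergent Fourier series if it agrees near each point with such a function, and this local property is preserved by division by a non-vanishing function. Hence $(1-z)G$ and the $(1-z)H(B)$ have summable Taylor coefficients. Equivalently, the Taylor coefficients of $G$, $Z$ and the $H(B)$ converge.

By \eqref{e:exp} and Proposition~\ref{p:coef}, $A\mapsto(\nu_n(A))_{n\ge0}$ is therefore a quasi-local function with values in the space of convergent sequences, with the supremum norm. The limit $\nu_\infty=\lim_z\M_z\beta$ is quasi-local and harmonic, and $\nu_\infty(\es)=A_0$. So $\nu_\infty=A_0h$. A local approximation takes only finitely many values, and these converge uniformly. The statement now follows from \eqref{e:approx}.
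\end{proof}

\noindent{\bf How we proceed.} The bounds \eqref{e:w2} and \eqref{e:w3} are in terms of $\Omega$ and $\Theta$, about which we know nothing so far. In the next section we bound these by a small multiple of the mean-square displacement, which closes the estimates.

\section{Infrared behavior: proof of Theorem \ref{t:two}}\label{s:ir}
Let $z_j=1-2^{-j}$. Fix $\eta>0$ and $j_0\ge1$ such that $\hat\nn\ne0$ and $\partial_z\Psi\le-1/(2A_0)$ for $|k|\le\eta$ and $z_{j_0}\le z\le1$. For $z<1$ in this range, $\Psi$ does not vanish, so it is positive. Hence $\Psi(k,1)\ge0$ and $\Psi(k,z)\ge\Psi(k,1)+(1-z)/(2A_0)$. Since $T_z\to\tau$ in $\ell^2$, we have $\hat\tau=1/\Psi(\cdot,1)$ a.e.\ on $\{|k|\le\eta\}$. With this version of $\hat\tau$,
\begin{equation}\label{e:ir}
0<\hat T_{z_j}(k)\le C\big(\hat\tau(k)\wedge2^j\big)\qquad(|k|\le\eta,\ j\ge j_0).
\end{equation}
Define
\[
V_j(m)=2^{-j}\sum_xm(x)^2T_{z_j}(x),\qquad V^*(M)=\sup_{j\ge j_0}V_j(|\cdot|)\,(1\wedge M2^{-j}).
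\]

\begin{lemma}[Decomposition by path length]\label{l:scales}
For each $\eps>0$ there are $C_\eps<\infty$ and $j_\eps\ge j_0$ such that
\[
\Omega(m)\le C_\eps\|m^2D\|_{3/2}+\eps\sup_{j\ge j_0}2^{-j}V_j(m)
\]
for every $m$. In case {\rm(a)} we also have $\Theta(2^i)\le C_\eps+\eps V^*(2^i)$ for $i\ge j_\eps$.
\end{lemma}

\begin{proof}
Let $\tau^{(j)}(x)$ be the probability that there is an open self-avoiding path from $0$ to $x$ with length in $(2^j,2^{j+1}]$. Such a path can be cut into five pieces in at least $c2^{4j}$ ways. Pivotal bonds lie on every path, so $\tau^{\le2^{j+1}}\le CT_{z_j}$. The BK inequality thus gives $\tau^{(j)}\le C2^{-4j}T_{z_j}^{*5}$.

Fix a summable $\vartheta\ge0$ with $\vartheta(0)=1$ whose Fourier transform is supported in $\{|l|\le\eta\}$. For instance, let $\hat\vartheta$ be a suitable product of tent functions. Then
\[
m^2\tau^{(j)}\le C2^{-4j}\,(m^2T_{z_j})*T_{z_j}^{*4}*\vartheta.
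\]
For $j\ge j_0$, by \eqref{e:ir}, the Fourier transform of the right-hand side is at most $C2^{-3j}V_j(m)(\hat\tau\wedge2^j)^4$ in modulus. Now
\[
\sum_{j\ge j_\eps}2^{-2j}(\hat\tau\wedge2^j)^4\le C\hat\tau^2,\qquad\sum_{j\ge j_\eps}2^{-3j}(\hat\tau\wedge2^j)^4\le C\hat\tau.
\]
By dominated convergence, as $j_\eps\to\infty$ the first sum tends to $0$ in $L^{3/2}$ and the second in $L^3$.

Let $L=2^{j_\eps}$. Since $\tau^{\le L}\le\sum_{\ell\le L}J^{*\ell}$, we have $\|m^2\tau^{\le L}\|_{3/2}\le C_L\|m^2D\|_{3/2}$. The bound on $\Omega$ follows from $\tau\le\tau^{\le L}+\sum_{j\ge j_\eps}\tau^{(j)}$ and the first sum. For $\Theta$, use $\tau^{\le2^i}\le\tau^{\le L}+\sum_{j_\eps\le j<i}\tau^{(j)}$ with the second sum, and $\tau^{>2^i}\le\sum_{j\ge i}\tau^{(j)}$ with the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
The first claim is part of Proposition~\ref{p:ren}.

\emph{An upper bound.} Let $|k|\le\eta$ and $z\in[z_{j_0},1)$. The arrays $\nn$ and $\dd$ are even, and $1-\cos(k\cdot x)=m_k(x)^2/2$. So \eqref{e:w2} gives
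\begin{equation}\label{e:diff}
\Psi(k,z)-\Psi(0,z)=z[\hat\tJ(0)-\hat\tJ(k)]+O(\Omega(m_k)).
\end{equation}
By \eqref{e:Psi} and \eqref{e:chi},
\[
\sum_xm_k(x)^2T_z(x)=2\hat T_z(0)\hat T_z(k)[\Psi(k,z)-\Psi(0,z)]\le C\,\frac{1-\hat D(k)+\Omega(m_k)}{(1-z)^2}.
\]
Lemma~\ref{l:scales} now gives
\begin{equation}\label{e:absorb}
\Omega(m_k)\le C_\eps\|m_k^2D\|_{3/2}+C\eps\big(1-\hat D(k)+\Omega(m_k)\big).
\end{equation}
Since $m_k$ is bounded, $\Omega(m_k)$ is finite, and for small $\eps$ it can be absorbed into the left-hand side. Also $\|m_k^2D\|_{3/2}\le\|m_k^2D\|_1=2[1-\hat D(k)]$. Hence $\Omega(m_k)\le C[1-\hat D(k)]$, and
\begin{equation}\label{e:msd}
\sum_xm_k(x)^2T_z(x)\le C(1-z)^{-2}[1-\hat D(k)].
\end{equation}
This extends to all $z\in[0,1)$ by monotonicity. It extends to all $k$ by \eqref{e:chi}, because $1-\hat D$ is bounded below outside a neighborhood of $0$ in the torus.

\emph{Case} (b). Here $\|m_k^2D\|_\infty\le C(|k|^2+|k|^{d+\alpha})=o(1-\hat D(k))$, so $\|m_k^2D\|_{3/2}=o(1-\hat D(k))$ as well. Since $\eps$ is arbitrary in \eqref{e:absorb},
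\begin{equation}\label{e:little}
\Omega(m_k)=o(1-\hat D(k)).
\end{equation}
Moreover $\tJ=p_cD+O(D^2)$, so $\hat\tJ(0)-\hat\tJ(k)\sim p_c[1-\hat D(k)]$. Together with \eqref{e:diff} and $\Psi(0,z)\sim(1-z)/A_0$, this proves \eqref{e:asym} with $K=p_cA_0$.

\emph{Case} (a). Write $V_j=V_j(|\cdot|)$. Letting $k\to0$ in \eqref{e:msd} gives $V_j\le C2^j$. So $V^*(M)<\infty$, and $\Omega(|\cdot|)<\infty$ by Lemma~\ref{l:scales}. By \eqref{e:w2}, $\nn$ and $\dd$ have finite second spatial moments. By symmetry,
\[
\Psi(k,z)-\Psi(0,z)=(\kappa(z)+o(1))|k|^2\qquad\text{as }k\to0,
\]
uniformly in $z\in[z_{j_0},1]$, where $\kappa$ is continuous and $\kappa(1)\ge0$. This proves \eqref{e:asym} with $K=A_0\kappa(1)/v$, provided that $\kappa(1)>0$.

Suppose that $\kappa(1)=0$. We have $\sum_x|x|^2T_z(x)=2d\kappa(z)\hat T_z(0)^2$, so $V_j\le C2^j|\kappa(z_j)-\kappa(1)|$. Now $\kappa(z)$ is a smooth function of $z$, $\hat\nn(0,z)$, $\hat\dd(0,z)$, and the sums $\sum_{x,n}c(x,n)|x|^2z^n$ for $c\in\{\nn,\dd\}$. Since $2^j(1-z_j^n)\le n\wedge2^j$, the bounds \eqref{e:w1} and \eqref{e:w3} give $V_j\le C(1+\Theta(2^j))$. By Lemma~\ref{l:scales},
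\[
V_j\le C'_\eps+C\eps V^*(2^j)\qquad(j\ge j_0).
\]
The definition of $V^*$ gives $V^*(2^j)(1\wedge M2^{-j})\le V^*(M)$. Therefore $V^*(M)\le C'_\eps+C\eps V^*(M)$ for all $M$, and so the sequence $V_j$ is bounded. By \eqref{e:chi} and Chebyshev's inequality, half of the mass of $T_{z_j}$ then lies in a fixed ball. This is impossible, because $T_{z_j}\le1$ and the mass diverges. Hence $\kappa(1)>0$.

In both cases the estimates hold up to $z=1$, which gives the asymptotics of $\hat\tau$.
\end{proof}

\section{Convergence as a stochastic process: proof of Propositions \ref{p:iic}--\ref{p:tight}}\label{s:proc}

\subsection{The IIC: proof of Proposition \ref{p:iic}}
Consider the probability measure $\chi(p)^{-1}\P_p(\mathrm d\omega)\1\{0\conn x\}$ on pairs $(\omega,x)$. Let $A_j$ be the vertex set of the first $j$ beads, seen from $t_j$. By factorization, a given value of the first $j$ beads has probability equal to its weight under $(Q^{(p)})^j$ times $h^p(A_j)$. This converges to its weight under $Q^j$ times $h(A_j)$. Since $h$ is harmonic and $h(\es)=1$, the limits are consistent probability distributions. So the law of the first $j$ beads converges in total variation, and the limits define an infinite string of finite beads.

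By \eqref{e:f2} with $\lambda=1$, a given vertex $a$ lies in a bead of index at least $j$ with probability at most $C\rho_j(a)$, uniformly in $p$. Given the cluster of $0$, the bonds not touching it are independent. Hence \eqref{e:iic} exists. It is the law of the infinite string, completed by independent percolation on the remaining vertices. In particular,
\begin{equation}\label{e:doob}
\Eiic\big[\e^{ik\cdot S_j}f(A_j)\big]=Q_k^j(fh)(\es).
\end{equation}

Under $\P_n^*$, the factor $h(A_j)$ is replaced by $\nu_{n-1-j}(A_j)/\nu_{n-1}(\es)$. So the total variation distance for the first $j$ beads is at most $Q^j|\nu_{n-1-j}/\nu_{n-1}(\es)-h|(\es)$. The distance is non-decreasing in $j$. Averaging over $j\in[(1-\delta)n,(1-\delta/2)n]$, we bound the distance in the proposition by
\[
C\delta^{-1}\Big\|\sup_{l\ge\delta n/2-1}|\nu_l-A_0h|\Big\|_*+\Big|\frac{A_0}{\nu_{n-1}(\es)}-1\Big|.
\]
This tends to $0$ by Proposition~\ref{p:ren}.\qed

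\subsection{Finite-dimensional distributions: proof of Proposition \ref{p:fdd}}
Let $\M_{k,z}=(1-z)\sum_lz^lQ_k^l$. By \eqref{e:contr}, this operator has norm at most $2$ for $\|\cdot\|_*$. As in \eqref{e:doob}, the expectation in the proposition equals $\M^{(1)}\cdots\M^{(I)}h(\es)$, where $\M^{(j)}=\M_{f_\alpha(n)k_j,\exp(-\mu_j/n)}$. Since $|f(\es)|\le\|f\|_*$, it suffices to show that
\begin{equation}\label{e:one}
\|\M_{k,z}h-\theta h\|_*\to0,\qquad\theta=\frac\mu{\mu+K|k_1|^\alpha},
\end{equation}
when $k=f_\alpha(n)k_1$, $z=\e^{-\mu/n}$ and $n\to\infty$.

By \eqref{e:asym} and Proposition~\ref{p:oz}, the scalars $(1-z)G$, $(1-z)Z$ and $(1-z)H(B)$ converge to $\theta$ times their limits for $k=0$. By quasi-locality, $\hat\pi_*$ and $\hat\pi_B$ converge in $\|\cdot\|_*$ to their values at $(0,1)$. So \eqref{e:exp} and Proposition~\ref{p:ren} give $\|(1-z)F-\theta A_0h\|_*\to0$.

Fix $M$. By \eqref{e:Qn1}, $|\nu_M-Q_k^M\beta_k|\le\sum_xm_k(x)\P(\Piv(0,x)\le M)$, which tends to $0$ uniformly in $A$. Also $\M_{k,z}Q_k^M\beta_k=z^{-M}(1-z)F+O(1-z)$, uniformly in $A$. Hence $\|\M_{k,z}\nu_M-\theta A_0h\|_*\to0$. Finally, $\|\nu_M-A_0h\|_*\to0$ as $M\to\infty$, and \eqref{e:one} follows.\qed

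\subsection{Tightness}
Let $q(R)=\sup_{|k|\le1/R}[1-\hat D(k)]$. We have $q(R/t)\le Ct^2q(R)$ for $t\ge1$, and $nq(R/f_\alpha(n))\to R^{-\alpha}$. For $|x|>R$, the average of $m_k(x)^2$ over $|k|\le1/R$ is bounded below. Since $\tau^{\le M}\le CT_{1-1/(2M)}$, the bounds \eqref{e:chi} and \eqref{e:msd} give, for $M\ge1$,
\begin{equation}\label{e:tail}
\sum_x\tau^{\le M}(x)\le CM,\qquad\sum_{|x|>R}\tau^{\le M}(x)\le CM^2q(R).
\end{equation}
In the same way, by \eqref{e:doob} and $h\le1$,
\begin{equation}\label{e:tail2}
\sum_{j\le M}\Piic(|S_j|>R)\le CM^2q(R).
\end{equation}

A \emph{ray} is an infinite self-avoiding open path $\gamma=(\gamma_i)_{i\ge0}$ from $0$. For indices $i\le j\le l$, put $\Delta(i,j,l)=|\gamma_j-\gamma_i|\wedge|\gamma_l-\gamma_j|$.

\begin{lemma}[No two oscillations in a short time]\label{l:osc}
For $1\le M\le T$ and $R>0$, the $\Piic$-probability that some ray has indices $i\le j\le l\le T$ with $l-i\le M$ and $\Delta(i,j,l)>R$ is at most $CTMq(R)^2$.
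\end{lemma}

\begin{proof}
Choose $L$ with $M\le2^L<2M$. Let $R_s=cR2^{(s-L)/8}$, with $c$ so small that $4\sum_{s\le L}R_s\le R$. Fix a ray. Call $i<j<l\le20T$ an \emph{$s$-bad} triple if $l-i\le2^{s+4}$ and $\Delta(i,j,l)>R_s$. Let $P_s\subset\N$ consist of $0$ and one uniform point from each block $[b2^s,(b+1)2^s)$, with all choices independent. Thus $P_0=\N$.

Suppose that, for every $s\le L$, the set $P_s\cup P_{s+1}$ contains no $s$-bad triple. We map $P_s$ to $P_{s+1}$ as follows, fixing common points. Let $a<b\le20T$ be consecutive points of $P_{s+1}$. Let $t^*$ be the first point of $P_s\cap(a,b)$ with $|\gamma_{t^*}-\gamma_a|>R_s$, if there is one. Send $t^*$ and the later points of this gap to $b$, and the other points of the gap to $a$. For $t^*<t<b$, the triples $(a,t^*,b)$ and $(a,t^*,t)$ are not bad. So $\gamma_b$ and $\gamma_t$ are both within $R_s$ of $\gamma_{t^*}$.

This map preserves order, moves indices by less than $2^{s+2}$, and moves positions by at most $2R_s$. Composing these maps sends a triple as in the lemma to a triple in $P_L$ of span at most $2^{L+4}$, which is either degenerate or not $L$-bad. Hence $\Delta(i,j,l)\le R_L+4\sum_{s<L}R_s\le R$.

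So if the ray has a triple as in the lemma, then every choice of the grids contains a bad triple. A given triple lies in $P_s\cup P_{s+1}$ with probability at most $8\cdot2^{-3s}$ if $i>0$, and at most $4\cdot2^{-2s}$ if $i=0$. Therefore
\begin{equation}\label{e:count}
\sum_{s\le L}\big(2^{-3s}N_s+2^{-2s}N'_s\big)\ge\tfrac18.
\end{equation}
Here $N_s$ is the number of vertex triples that occur as an $s$-bad triple of some ray, and $N_s'$ counts those with first vertex $0$.

The event that $(x_1,x_2,x_3)$ is counted by $N_s$ depends on boundedly many beads. Apply the BK inequality before taking the limit $p\nearrow p_c$. The connection from $x_3$ to $x$ cancels the factor $\chi(p)$. So the event has probability at most
\[
\tau^{\le20T}(x_1)\,\tau^{\le2^{s+4}}(x_2-x_1)\,\tau^{\le2^{s+4}}(x_3-x_2),
\]
and it is empty unless both differences exceed $R_s$ in norm. By \eqref{e:tail}, $\Eiic N_s\le CT2^{4s}q(R_s)^2$ and $\Eiic N'_s\le C2^{4s}q(R_s)^2$. The left-hand side of \eqref{e:count} thus has mean at most
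\[
CT\sum_{s\le L}2^sq(R_s)^2\le CTq(R)^2\sum_{s\le L}2^s2^{(L-s)/2}\le CTMq(R)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tight}]
Every vertex of a sausage lies on a possibly trivial ear attached to the rails. So Lemma~\ref{l:diag} gives $\sum_u\E[|\Sa_0|;\Piv(0,u)=0]<\infty$. Deleting a set $A$ can only shrink a sausage. Using \eqref{e:doob}, $h\le1$ and $\|1\|_*<\infty$, we get
\begin{equation}\label{e:ui}
\begin{gathered}
\frac1n\sum_{i<n}\Eiic\big[|\Sa_i|;\,|\Sa_i|>L\big]\le\epsilon(L),\\
\sum_{i<n}\Piic(|u_i-t_i|>R)\le Cn\sum_{|u|>R}\tau(u)^2,
\end{gathered}
\end{equation}
where $\epsilon(L)$ is bounded and tends to $0$ as $L\to\infty$.

Fix $T$. By \eqref{e:ui}, the first $nT+1$ sausages have total size at most $T'n$, with probability close to $1$ when $T'$ is large. Any $\delta n+2$ consecutive sausages among them have total size at most $L(\delta n+2)+\sum_{i\le nT}|\Sa_i|\1\{|\Sa_i|>L\}$. For each $\delta'>0$, this is at most $\delta'n$ with probability tending to $1$ as $n\to\infty$, then $\delta\to0$, and then $L\to\infty$.

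Let $w_n(\delta)$ be the supremum of $|X_n(t)-X_n(t')|\wedge|X_n(t'')-X_n(t)|$ over $t'\le t\le t''\le T$ with $t''-t'\le\delta$. Every ray visits $S_0,S_1,\dots$ in order, and takes at most $|\Sa_i|$ steps from $S_i$ to $S_{i+1}$. So, on the events above, Lemma~\ref{l:osc} bounds the probability of $w_n(\delta)>a$ by $CT'\delta'a^{-2\alpha}$ for large $n$. Hence
\[
\lim_{\delta\to0}\limsup_n\Piic(w_n(\delta)>a)=0,\qquad\lim_{a\to\infty}\limsup_n\Piic(w_n(T)>a)=0,
\]
where for the second limit we take $\delta'=T'$.

Next let $\delta\le T/2$. If $\sup_{t\le\delta}|X_n(t)|>2a$ and $w_n(2\delta)\le a$, then $|X_n(t)|>a$ throughout $[\delta,2\delta]$. By \eqref{e:tail2}, this has probability at most $C\delta a^{-\alpha}$ for large $n$. Taking $\delta$ small controls $X_n$ near time $0$. Taking $\delta=T/2$ and $a$ large shows that $\sup_{t\le T/2}|X_n(t)|$ is tight. Since $T$ is arbitrary, these bounds imply tightness \cite[Sections 12, 13 and 16]{Bil}.

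It remains to treat the sausages. Let $R=a/f_\alpha(n)$. By Lemma~\ref{l:diag}, $\sum_um(u)^2\tau(u)^2\le C\Omega(m)$. This is finite for $m=|\cdot|$ in case (a), and it is $o(1-\hat D(k))$ for $m=m_k$ in case (b), by \eqref{e:little}. In both cases $n\sum_{|u|>R}\tau(u)^2\to0$. So by \eqref{e:ui}, with high probability $|u_i-t_i|\le R$ for all $i\le nT$.

On this event, suppose that some $y\in\Sa_i$ has $|y-t_i|>2R$. Then some ray visits $t_i$, $y$ and $u_i$ within $|\Sa_i|$ steps, and $\Delta>R$ for this triple. By Lemma~\ref{l:osc}, this has probability at most $CT'\delta'a^{-2\alpha}$, up to the exceptional events above. Since $\delta'$ is arbitrary, the proof is complete.
\end{proof}

\section{The backbone as a set, and its length: proof of Theorem \ref{t:set}}\label{s:set}
(i) The map that sends a path to the closure of its range on $[0,T]$ is continuous at every path that is continuous at $T$. Since $S_i\in\Sa_i$, the claim follows from Theorem~\ref{t:main} and Proposition~\ref{p:tight}.

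(ii) Both quantities have the form $n+\sum_{i<n}\xi_i$. Here $\xi_i\in[0,|\Sa_i|]$ is the distance or the resistance from $t_i$ to $u_i$, which is a function of bead $i$. By \eqref{e:ui}, it suffices to prove a law of large numbers for $\xi_i\wedge L$. So we assume that $\xi_i$ is bounded.

Define $s(A)$ as $Qh(A)$, but with the value $\xi$ of the new bead inserted in the expectation. Then $0\le s\le Ch$. If $\mathcal F_i$ is generated by the first $i$ beads, then
\[
\Eiic[\xi_{i+l}\mid\mathcal F_i]=Q^ls(A_i)/h(A_i).
\]
The function $s$ is quasi-local. Indeed, restricting to $\C(0)\subset\Lambda_r$ and $v\in\Lambda_r$ changes it by a uniformly small amount when $r$ is large. If we then replace $h$ by $h(\,\cdot\cap\Lambda_{r'})$ with $r'\ge2r$, the result is local. By Lemma~\ref{l:h}, the error is at most $\langle\phi,A\rangle$, where $\phi(a)=C\sum_{v\in\Lambda_r}\tau(a-v)\1\{a-v\notin\Lambda_{r'}\}$. This satisfies $\sum_a\phi(a)\rho(a)\to0$ as $r'\to\infty$.

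By Lemma~\ref{l:lim} and Proposition~\ref{p:liou}(a), there are a constant $c_\xi$ and a sequence $z\nearrow1$ along which $\|\M_zs-c_\xi h\|_*\to0$. For fixed $l$, the variables $\xi_{i+l}-\Eiic[\xi_{i+l}\mid\mathcal F_i]$ are bounded, and they are orthogonal when their indices $i$ differ by more than $l$. Hence $n^{-1}\sum_{i<n}\big(\xi_i-Q^ls(A_i)/h(A_i)\big)\to0$ in $L^1$. Average over $l$ with weights $(1-z)z^l$ and use \eqref{e:doob}. This gives
\[
\limsup_{n\to\infty}\Eiic\Big|\frac1n\sum_{i<n}\xi_i-c_\xi\Big|\le\|\M_zs-c_\xi h\|_*,
\]
and the right-hand side can be made arbitrarily small.\qed

\end{document}
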